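\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\dd{\mathcal{D}}
\def\ee{\mathcal{E}}
\def\LL{\mathcal{L}}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fs{\mathfrak{s}}
\def\Ad{\mathop{\rm Ad}\nolimits}
\def\re{\mathop{\rm Re}\nolimits}

\begin{document}

\title{Eigenfunctions on compact locally symmetric spaces\\ and random Bowen--Series transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma\backslash X$ be a compact locally symmetric manifold of non-compact type, of arbitrary dimension and rank. We construct a random expanding transformation of finitely many copies of the Furstenberg boundary, whose branches are finitely many elements of $\Gamma$. Let $\LL_\nu$ be its complex Ruelle operator. For every real spectral parameter $\nu$ in the positive Weyl chamber, outside a fixed neighborhood of the walls, we prove that the smooth solutions of the finite-term equation $\LL_\nu\psi=\psi$ are in bijection with the joint eigenfunctions of parameter $\nu$ on $\Gamma\backslash X$. These parameters make up a density one part of the spectrum. In rank one, the correspondence covers every Laplace eigenvalue above the bottom of the spectrum of $X$. This extends the Lewis--Zagier correspondence from hyperbolic surfaces to compact quotients of every dimension and rank.
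\end{abstract}

\section{Introduction}

Consider a Riemannian symmetric space $X=G/K$ with origin $o$, where $G$ is a connected semisimple Lie group with finite center and no compact factor. Let $G=KAN$ be an Iwasawa decomposition, $r=\dim\fa$ the rank, $\fa^+$ the open positive chamber, $\rho$ the half sum of the positive roots with multiplicities, and $M$ the centralizer of $A$ in $K$. The boundary of $X$ is $B=K/M=G/MAN$. The Busemann vector $b(x,\xi)\in\fa$ is defined by
\[
b(ke^Hn\,o,kM)=H,\qquad k\in K,\ H\in\fa,\ n\in N.
\]
For $\nu\in\fa^*$, the wave $x\mapsto e^{(\rho+i\nu)(b(x,\xi))}$ is a joint eigenfunction of the invariant differential operators of $X$. Given a torsion-free co-compact lattice $\Gamma\subset G$, let $\ee_\nu$ be the space of $\Gamma$-invariant functions on $X$ with the same joint eigenvalues. In rank one, for instance in hyperbolic space of any dimension, this is the eigenvalue problem
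\[
\Delta f=-(|\rho|^2+|\nu|^2)f,\qquad f\circ\gamma=f\quad(\gamma\in\Gamma).
\]
Each $f\in\ee_\nu$ has a unique {\it Helgason distribution} $\dd_f$ on $B$, such that
\[
f(x)=\int_B e^{(\rho+i\nu)(b(x,\xi))}\,\dd_f(d\xi).
\]

When $X$ is the Poincar\'e disk, Pollicott \cite{Po} proved that $\dd_f$ is fixed by the dual of the Ruelle operator of the Bowen--Series map \cite{BS}. Lopes and Thieullen \cite{LT} turned $\dd_f$ into a nonzero fixed function of the operator itself, as a step in the program of Lewis and Zagier \cite{LZ}. The aim of this program is to identify automorphic eigenfunctions with the regular solutions, called {\it period functions}, of a functional equation on the boundary with finitely many terms.

The construction in \cite{LT} depends on two features of surfaces. The Bowen--Series map has a Markov partition into intervals, and $\dd_f$, being the derivative of a H\"older function \cite{Ot}, can be restricted to an interval. In higher dimension one has in general no such partition, and $\dd_f$ is much more singular. In higher rank there is a further difficulty. The existence of a solution to one Fredholm equation is a single complex condition on $\nu$, and this condition would have to cut out a discrete subset of $\RR^r$. We show that the program can nevertheless be carried out, provided that the branch of the boundary map is chosen at random.

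For $x=go$, let $\mu_x$ and $|\cdot|_x$ be the images by $g$ of the $K$-invariant probability measure on $B$ and of the Riemannian metric induced on $B$ by the Killing form. A {\it random Bowen--Series transformation} consists of a finite union of orbits $Z=\Gamma z_1\sqcup\dots\sqcup\Gamma z_q\subset X$ and of $\Gamma$-invariant transition probabilities $p(z,z',\xi)\geq0$, for $z,z'\in Z$ and $\xi\in B$, such that:
\begin{enumerate}
\item $p$ is smooth in $\xi$, vanishes when $d(z,z')$ is large, and $\sum_{z'}p(z,z',\xi)=1$;
\item for some $\theta<1$, we have $|\cdot|_z\leq\theta|\cdot|_{z'}$ on $T_\xi B$ whenever $p(z,z',\xi)\neq0$.
\end{enumerate}
Modulo $\Gamma$, the step $(z,\xi)\mapsto(z',\xi)$ is an expanding random map of $q$ copies of $B$, with finitely many branches, all in $\Gamma$. Its Ruelle operator acts on $\Gamma$-invariant functions on $Z\times B$ by
\[
(\LL_\nu\psi)(z',\xi)=\sum_{z\in Z}p(z,z',\xi)\,e^{-(\rho+i\nu)(b(z',\xi)-b(z,\xi))}\,\psi(z,\xi).
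\]
On the disk, the exponential is the usual weight $|T'|^{-1/2-i\nu}$ of a branch $T$. In terms of $\psi_j=\psi(z_j,\cdot)$, the equation $\LL_\nu\psi=\psi$ is the finite-term equation
\[
\psi_j(\xi)=\sum_{l=1}^q\sum_{\gamma\in\Gamma}p(\gamma z_l,z_j,\xi)\,e^{(\rho+i\nu)(b(\gamma z_l,\xi)-b(z_j,\xi))}\,\psi_l(\gamma^{-1}\xi).
\]
An eigenfunction $f\in\ee_\nu$ defines the distribution
\[
\langle u_f,\psi\rangle=\sum_{j=1}^q\int_B\psi_j(\xi)\,e^{(\rho+i\nu)(b(z_j,\xi))}\,\dd_f(d\xi).
\]
It is fixed by $\LL_\nu^*$ because the probabilities add up to $1$. The problem is to choose one transformation for which $\LL_\nu^*$ has no other fixed point, simultaneously for an unbounded set of $\nu$. The proof rests on:
\begin{itemize}
\item a smooth random walk on the group $AN$, of which our transformation is a discretization with the same mean Busemann vector;
\item Sobolev norms on $\Gamma\backslash G$, scaled root by root, in which the discretization error is small uniformly in $\nu$;
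\item an a priori estimate for the smooth walk, obtained from central elements of the enveloping algebra that are adapted to $\nu$.
\end{itemize}

\begin{theorem}\label{main}
There is $T_0>0$, depending only on $G$, such that every torsion-free co-compact lattice $\Gamma\subset G$ admits a random Bowen--Series transformation with the following properties. Let $\nu\in\fa^*$ satisfy
\begin{equation}\label{regular}
\langle\nu,\alpha\rangle\geq T_0\quad\text{for every positive root }\alpha.
\end{equation}
\begin{enumerate}
\item The map $f\mapsto u_f$ is a bijection from $\ee_\nu$ onto the space of distributions fixed by $\LL_\nu^*$.
\item For each $f\in\ee_\nu$ there is a unique $C^\infty$ solution $\psi_f$ of $\LL_\nu\psi_f=\psi_f$ such that
\[
\langle u_{f'},\psi_f\rangle=\int_{\Gamma\backslash X}f'\,\bar f\,dx\qquad\text{for all }f'\in\ee_\nu.
\]
The map $f\mapsto\psi_f$ is a conjugate-linear bijection from $\ee_\nu$ onto the space of all $C^\infty$ solutions.
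\item The operator $\LL_\nu$ has no Jordan block at the eigenvalue $1$.
\end{enumerate}
If $X$ has rank one, then $T_0$ can be any prescribed positive number.
\end{theorem}

In particular, in the region (\ref{regular}), the functional equation has a nonzero solution exactly when $\nu$ is in the spectrum, and it gives the right multiplicity. Since $\ee_\nu$ depends only on the Weyl orbit of $\nu$, the choice of a chamber is no restriction. By the Weyl law and the local estimates of \cite{DKV}, the parameters (\ref{regular}) have density one in the spectrum. In rank one, a small $T_0$ covers every eigenvalue larger than $|\rho|^2$. We make no claim about the remaining parameters, which are either not real or close to a wall. Our period functions are smooth on all of $B$, whereas those of \cite{LT} are piecewise analytic.

The correspondence was discovered for the modular group, through the work of Mayer \cite{Ma} and of Lewis and Zagier \cite{LZ}. It has been extended to many other hyperbolic surfaces; see \cite{MP} and the survey \cite{Poh}. Bunke and Olbrich \cite{BO} in rank one, and Bruggeman, Lewis and Zagier \cite{BLZ} for surfaces, relate eigenfunctions to group cohomology. Eigenfunctions have also been identified with first band resonant states of the geodesic flow by Dyatlov, Faure and Guillarmou \cite{DFG} and by Guillarmou, Hilgert and Weich \cite{GHW}, and of the Weyl chamber flow by Hilgert, Weich and Wolf \cite{HWW}. These states are the flat distributions of Section~2, and they are defined by differential equations on $\Gamma\backslash G$. Transfer operators in higher rank have recently been studied for Euclidean buildings \cite{HKW}. We know of no earlier finite-term transfer operator that detects the spectrum of an arbitrary compact hyperbolic manifold, or of a compact irreducible quotient of higher rank.

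Several of our tools adapt known ideas. The induction on horospherical derivatives follows the band structure of \cite{DFG}. The use of central elements is a quantitative form of the lemma of Casselman and Osborne \cite{CO}. Transfer operators built from overlapping contractions with smooth weights go back to Ruelle \cite{Ru}. Discretizing a walk without creating new harmonic functions is in the spirit of Lyons and Sullivan \cite{LS}, although our method is different.

\section{Preliminary results}

The map $g\mapsto(go,gMAN)$ identifies $G/M$ with $X\times B$. Let $S=AN$, with Lie algebra $\fs$, and put $\log(e^Hn)=H$. Right multiplication by $y\in S$ fixes $\xi$ and adds $\log y$ to $b(x,\xi)$. We denote right translation by $R$, and we let $\fg$ act by left-invariant vector fields. Set
\[
R_\nu(y)=e^{(\rho-i\nu)(\log y)}R(y),\qquad y\in S.
\]
This is a representation of $S$. Its differential $\nabla$ is given by $\nabla_E=E$ for $E\in\fn$, and by $\nabla_H=H+(\rho-i\nu)(H)$ for $H\in\fa$. A distribution $u$ on $G/M$ is {\it flat} if $\nabla u=0$. Equivalently,
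\[
u(x,\xi)=e^{(-\rho+i\nu)(b(x,\xi))}\dd(\xi)
\]
for a distribution $\dd$ on $B$, viewed as a generalized function by means of $\mu_o$. Since $d\mu_x=e^{2\rho(b(x,\xi))}d\mu_o$, the Poisson representation takes the following form.

\begin{theorem}[\cite{OS}, \cite{BanS}]\label{poisson}
For real $\nu$, the formula $f(x)=\int u(x,\xi)\,d\mu_x(\xi)$ defines a $G$-equivariant bijection between flat distributions and joint eigenfunctions of parameter $\nu$ with at most exponential growth.
\end{theorem}

Thus $\ee_\nu$ corresponds to the $\Gamma$-invariant flat distributions. With the pairing $\langle u,\psi\rangle=\sum_j\int u(z_j,\xi)\psi_j(\xi)\,d\mu_{z_j}$, their restrictions to $Z\times B$ are the $u_f$, and
\begin{equation}\label{dual}
(\LL_\nu^*u)(z,\xi)=\sum_{z'}p(z,z',\xi)\,e^{(\rho-i\nu)(b(z',\xi)-b(z,\xi))}\,u(z',\xi).
\end{equation}

We first choose the smooth walk. We use on $\fg$ the inner product defined by the Killing form and the Cartan involution. Let $dy$ be the left Haar measure of $S$ that corresponds to the volume of $X$. Fix a smooth, compactly supported probability density $\kappa$ on $S$, invariant under conjugation by $M$, such that on its support
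\begin{equation}\label{contract}
\log y\in\fa^+,\qquad\|\Ad(y^{-1})|_\fn\|\leq\theta<1.
\end{equation}
This holds if the support is close enough to a compact subset of $\exp\fa^+$. For $\phi\in C_c^\infty(S)$ we write $R_\nu(\phi)=\int\phi(y)R_\nu(y)\,dy$, and we put
\[
P=R_\nu(\kappa),\qquad\hat\kappa(\zeta)=\int\kappa(y)e^{\zeta(\log y)}\,dy\quad(\zeta\in\fa_\CC^*).
\]
If $\zeta$ stays in a bounded set and $\re\zeta\leq0$ on $\fa^+$, then
\begin{equation}\label{symbol}
|1-\hat\kappa(\zeta)|\geq c|\zeta|^2.
\end{equation}
Indeed, $\re(1-\hat\kappa(\zeta))>0$ for such $\zeta\neq0$, and $\re(1-e^w)\geq c|w|^2$ for small $w$ with $\re w\leq0$.

In rank one we identify $\fa$ with $\RR$, and we also require
\begin{equation}\label{rankone}
\hat\kappa(\zeta)\neq1\qquad\text{if }\zeta\neq0\text{ and }\re\zeta\leq\rho+1.
\end{equation}
To achieve this, note that $\hat\kappa$ tends to $0$ at infinity in vertical strips. Hence $0$ is the only zero of $1-\hat\kappa$ in some half-plane $\re\zeta\leq\eta$ with $\eta>0$. It suffices to contract the law of $\log y$ by a small factor, and to shrink the support in the $N$ direction so as to keep (\ref{contract}).

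We next discretize the walk. Take a $\Gamma$-invariant Borel partition of $X$ into sets $F_z$ of diameter at most $\delta\leq1$ and of volume $w_z>0$, finite modulo $\Gamma$. We label them by points $z\in F_z$ that form a $\Gamma$-invariant set $Z$. For $g\in G$ and $z\in X$, define $y(g,z)\in S$ by $g\,y(g,z)\,o=z$. We set
\[
p(g,z)=w_z\,\kappa(y(g,z))\,\big(1+\ell_g(\log y(g,z))\big),\qquad z\in Z,
\]
where $\ell_g$ is the affine function on $\fa$ determined by
\begin{equation}\label{moments}
\sum_zp(g,z)\,\varphi(\log y(g,z))=\int\kappa(y)\varphi(\log y)\,dy\qquad\text{for all affine }\varphi.
\end{equation}
This is a linear system for $\ell_g$. Its matrix is a Riemann sum for the Gram matrix of the affine functions in $L^2(\kappa\,dy)$, and its right-hand side is the error in a Riemann sum. So, for small $\delta$, the function $\ell_g$ exists, and it is $O(\delta)$ together with each of its left-invariant derivatives in $g$.

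The function $p(g,z)$ is nonnegative, $\Gamma$-invariant and right $M$-invariant. We may write it as $p(x,z,\xi)$, where $(x,\xi)=gM$. By (\ref{moments}) its sum over $z$ is $1$. The action of $\Ad(y)$ on $\fg/(\fm+\fs)$ is the transpose of $\Ad(y^{-1})|_\fn$, so (\ref{contract}) gives the expansion property. Restricting $x$ to $Z$, we obtain a random Bowen--Series transformation. It does not depend on $\nu$.

\begin{lemma}\label{fredholm}
There is an integer $m_0$, independent of $\Gamma$, $\nu$ and the small mesh $\delta$, such that $\LL_\nu$ has essential spectral radius less than $1$ on $C^m$ for all $m\geq m_0$. Every fixed function of class $C^{m_0}$ is smooth, and every fixed distribution of $\LL_\nu^*$ has order at most $m_0$.
\end{lemma}

\begin{proof}
We have $p(z,z',\xi)\leq2\|\kappa\|_\infty w_{z'}$, and $p$ has bounded range. Hence $\sum_zw_zp(z,z',\xi)\leq C_1w_{z'}$, where $C_1$ depends only on $\kappa$. The exponential weights have modulus at most $1$. Therefore the weights of $\LL_\nu^n$ at any point have total modulus at most $C_1^n\max w_z/\min w_z$. The expansion property and the Leibniz rule give
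\[
\|\LL_\nu^n\psi\|_{C^m}\leq C(C_1\theta^m)^n\|\psi\|_{C^m}+C_n\|\psi\|_{C^{m-1}},
\]
with $C$ independent of $n$. By Hennion's theorem \cite{Hen}, such an inequality with a compact lower-order term bounds the essential spectral radius by $C_1\theta^m$. Choose $m_0\geq1$ with $C_1\theta^{m_0}<1$.

For $m\geq m_0$, the operator $1-\LL_\nu$ is Fredholm of index zero on $C^m$. As $m$ grows, its kernel decreases and the kernel of its dual increases. So both kernels are constant.
\end{proof}

We now introduce the norms. From here on $\nu$ is dominant, and {\it all constants are independent of $\nu$}. Put $T_\alpha=1+\langle\nu,\alpha\rangle$. Choose orthonormal bases $(H_j)$ of $\fa$, $(Y_l)$ of $\fm$ and $(E_i)$ of $\fn$, with $E_i$ in the root space of a root $\alpha_i$. Let $\bar E_i$ be the image of $E_i$ under the Cartan involution. We denote by $X_1,\dots,X_{\dim G}$ the skew-symmetric operators
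\[
\bar X_i=\bar E_i/T_{\alpha_i},\qquad Y_l,\qquad H_j-i\nu(H_j),\qquad E_i.
\]
Their brackets are linear combinations of the $X_a$ and of $1$, with bounded coefficients. This follows from three facts: $T_{\alpha+\beta}\leq T_\alpha T_\beta$; $T_\beta\leq T_\alpha$ when $\alpha-\beta$ is a sum of positive roots; and the $\fa$-component of $[E_i,\bar E_j]$ is $-\delta_{ij}$ times the vector dual to $\alpha_i$.

We call an element of the enveloping algebra $U(\fg)$, depending on $\nu$, {\it bounded} if it is a polynomial in the $X_a$ of bounded degree and with bounded coefficients. Reordering the monomials preserves these bounds. The operators $\nabla_{E_i}$ and $\nabla_{H_j}$ are bounded. On $\Gamma\backslash G$, let
\[
\Lambda=1-\sum X_a^2,\qquad\|u\|_s=\|\Lambda^{s/2}u\|_{L^2},\qquad\|u\|_{s,k}^2=\sum_{|I|\leq k}\|\nabla^Iu\|_s^2,
\]
where $I$ runs over the words in our basis of $\fs$. For each $\nu$, the norm $\|\cdot\|_s$ defines the usual Sobolev space $H^s$. The group $M$ acts on it by isometries. The decomposition of $L^2(\Gamma\backslash G)$ into irreducible representations is orthogonal for all these norms.

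\begin{lemma}\label{sobolev}
Let $s$ be an integer. The following bounds are uniform in $\nu$.
\begin{enumerate}
\item A bounded element of degree $d$ maps $H^s$ boundedly to $H^{s-d}$.
\item The operators $R_\nu(y)$ are bounded on $H^s$, for $y$ in a compact subset of $S$.
\item Multiplication by $\varphi$ has norm at most $C\|\varphi\|_{C^{|s|}}$ on $H^s$.
\item For $\phi\in C_c^\infty(S)$, the operators $\nabla^IR_\nu(\phi)\nabla^J$ are bounded on $H^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\geq1$, the difference $\Lambda^s-\sum_{|I|=s}(X^I)^*X^I$ is bounded and of degree at most $2s-1$. By induction and the Cauchy--Schwarz inequality, as in \cite{Ne}, the norm $\|u\|_s$ is uniformly equivalent to $\sum_{|I|\leq s}\|X^Iu\|_{L^2}$. Moreover, $\Ad(y)$ has a bounded matrix in the basis $(1,X_a)$, since $\mathrm{ad}\,\fs$ does. This proves the first three assertions for nonnegative indices. The other indices follow by duality and composition. Finally, integration by parts gives $\nabla^IR_\nu(\phi)\nabla^J=R_\nu(\phi')$, with $\phi'$ independent of $\nu$.
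\end{proof}

Let $C_0$ be the maximum of $e^{\rho(\log y)}$ on the support of $\kappa$. {\it We fix an even integer $s>m_0+\dim G$ such that $C_0\theta^s<1$.} Let $\mathcal S$ be the space of $\Gamma$-invariant $u(x,\xi)$ that depend smoothly on $x\in X$, with values in the distributions of order at most $m_0$ on $B$. Since $\nabla$ differentiates at fixed $\xi$, all the norms $\|u\|_{-s,k}$ are finite on $\mathcal S$. We extend (\ref{dual}) to an operator on $\mathcal S$ by
\[
(\tilde Pu)(x,\xi)=\sum_{z\in Z}p(x,z,\xi)\,e^{(\rho-i\nu)(b(z,\xi)-b(x,\xi))}\,u(z,\xi).
\]
Both $P$ and $\tilde P$ fix the flat elements. Their difference is controlled by the finite family of derivatives
\[
\omega(u)=\big(E_iu,\ \nabla_{H_j}\nabla_{H_l}u\big)_{i,j,l}.
\]
In higher rank it is essential that the first derivatives along $\fa$ do not appear here, because (\ref{symbol}) is only quadratic. This is the reason for condition (\ref{moments}).

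\begin{proposition}\label{quadrature}
Let $k=s+\dim X+2$. For every $k'$ there is $C$, independent of $\nu$ and of the partition, such that
\[
\|(\tilde P-P)u\|_{-s,k'}\leq C\delta\,\|\omega(u)\|_{-s,k},\qquad u\in\mathcal S.
\]
\end{proposition}

\begin{proof}
By a partition of unity on $\Gamma\backslash X$ and a mollification in $\xi$, we may assume that $u$ is smooth. For fixed $z$, the function $g\mapsto(R_\nu(y(g,z))u)(g)$ is flat. Hence
\[
\nabla^I(\tilde P-P)u(g)=\int_S(R_\nu(y)u)(g)\,dm_g^I(y),
\]
where, with $\partial^I$ denoting the left-invariant derivative in $g$ along $\fs$,
\[
m^I_g=\sum_{z\in Z}\partial^Ip(g,z)\,\delta_{y(g,z)}-\int_X\partial^I\big(\kappa(y(g,z))\big)\,\delta_{y(g,z)}\,dz.
\]
These signed measures are supported in a fixed compact set, and they have two properties.

First, they annihilate the affine functions of $\log y$. Indeed, $\log y(g,z)=b(z,\xi)-b(x,\xi)$. So (\ref{moments}) can be written with affine functions of $b(z,\xi)$, and then differentiated along $\fs$, which leaves $\xi$ fixed.

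Second, for $\varphi\in C^\infty(S)$, the $\Gamma$-invariant function $g\mapsto\int\varphi\,dm^I_g$ has $C^s$ norm at most $C_I\delta\|\varphi\|_{C^{s+1}}$. Indeed, up to the terms containing $\ell_g=O(\delta)$, each of its derivatives is the error in a Riemann sum.

By the first property, we may replace $R_\nu(y)u$ with
\[
U(y)=R_\nu(y)u-u-\nabla_{\log y}u.
\]
We have $U(e)=0$. The left-invariant derivatives of $U$ are $R_\nu(y)E_iu$ and $(R_\nu(y)-1)\nabla_{H_j}u$. The latter vanishes at $e$, and its own derivatives are $R_\nu(y)\nabla_{H_l}\nabla_{H_j}u$ and $R_\nu(y)(\nabla_{H_j}-\alpha_i(H_j))E_iu$. So, on compact sets, the map $U:S\to H^{-s}$ has $C^k$ norm at most $C\|\omega(u)\|_{-s,k}$.

Multiply $U$ by a cutoff, and expand it in a Fourier series $\sum_ne_n(y)U_n$ in a coordinate box of $S$. Then $\|U_n\|_{-s}\leq C(1+|n|)^{-k}\|\omega(u)\|_{-s,k}$, and
\[
\nabla^I(\tilde P-P)u=\sum_n\Big(\int e_n\,dm^I_g\Big)U_n.
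\]
We conclude by the second property and Lemma \ref{sobolev}, since $\sum(1+|n|)^{s+1-k}$ converges.
\end{proof}

The next lemma will allow us to lose any fixed number of derivatives and recover them at the end.

\begin{lemma}\label{recover}
Consider distributions $v$ on $\Gamma\backslash G$ whose $M$-types lie in a fixed finite set.
\begin{enumerate}
\item Let $d>0$ be even, and suppose that $\|\Ad(y^{-1})|_\fn\|\leq\eta$ on the support of $\phi\in C_c^\infty(S)$. Then
\[
\|R_\nu(\phi)v\|_{-d}\leq C_d\,\eta^d\,\|\phi\,e^{\rho\circ\log}\|_{L^1}\|v\|_{-d}+C_{d,\phi}\|v\|_{-d-1}.
\]
\item Let $\tau$ be a finite-dimensional representation of $S$ with $\|\tau\|\leq1$ on the support of $\kappa$. Suppose that a vector-valued $v\in H^{-s}$ satisfies $v=R_\nu(\kappa\tau)v+h$. Then, for all $s'$ and $k$,
\[
\|v\|_{-s,k}\leq C\big(\|v\|_{-s'}+\|h\|_{-s,k}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
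Write $v=\Lambda^{d/2}w$, so that $w$ has the same $M$-types as $v$. We move $R_\nu(y)$ across $\Lambda^{d/2}$, put the factors $\bar X_i$ on the left, and move the remaining factors back across $R_\nu(y)$. This gives
\[
R_\nu(y)\Lambda^{d/2}=\sum_{|J|+|I|+|L|\leq d}c_{JIL}(y)\,\bar X^JR_\nu(y)\nabla^IY^L.
\]
The coefficients are smooth, with bounds on compact sets that are uniform in $\nu$.

Modulo $\fm+\fs$, the element $\Ad(y)\bar X_i$ is a combination of those $\bar X_j$ for which $\alpha_i-\alpha_j$ is zero or a sum of positive roots. Its coefficients are at most $\eta T_{\alpha_j}/T_{\alpha_i}\leq\eta$. Hence $|c_{JIL}|\leq C_d\eta^d$ when $|J|=d$. Since $R(y)$ is unitary on $L^2$, these terms give the first part of the bound. In the other terms $|J|<d$. There we integrate $\nabla^I$ by parts, and we use that $Y^L$ is bounded on the given $M$-types. Their contribution is at most $C\|w\|_{-1}=C\|v\|_{-d-1}$.

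For the second assertion, iterate the equation $n$ times. Apply the first assertion to the matrix entries of $R_\nu(\kappa\tau)^n=R_\nu(\kappa^{*n}\tau)$. We get
\[
\|v\|_{-s}\leq C(C_0\theta^s)^n\|v\|_{-s}+C_n\|v\|_{-s-1}+C_n\|h\|_{-s}.
\]
Choose $n$ large, and use $\|v\|_{-s-1}\leq\epsilon\|v\|_{-s}+C_\epsilon\|v\|_{-s'}$, which follows from the spectral theorem. This proves the case $k=0$. The general case follows from the equation and the last part of Lemma \ref{sobolev}.
\end{proof}

It remains to construct the central elements. Let $\mathfrak t$ be a Cartan subalgebra of $\fm$, and let $\fh=\fa+\mathfrak t$. Let $W$ be the Weyl group of $(\fg_\CC,\fh_\CC)$. It acts on the real span $V$ of the roots, a Euclidean space that contains $\fa^*$. We put $T=\min_{\alpha>0}\langle\nu,\alpha\rangle$, the minimum being over the positive roots of $\fa$.

\begin{lemma}\label{weyl}
Suppose that $T\geq1$. For each $j$ there is a $W$-invariant polynomial $Q_j$ on $V$, of bounded degree, such that the polynomial $x\mapsto Q_j(\nu+x)-x(H_j)$ has coefficients $O(1/T)$.
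\end{lemma}

\begin{proof}
Let $\varpi_1,\dots,\varpi_r\in\fa^*$ be the basis dual to the simple roots of $\fa$. Order it so that $\nu=\sum\nu_l\varpi_l$ with $T\leq\nu_1\leq\dots\leq\nu_r$. Let $W_l$ be the subgroup of $W$ that fixes $\varpi_{l+1},\dots,\varpi_r$. We claim that
\[
c\nu_l\leq|w\nu-\nu|\leq C\nu_l\qquad\text{for }w\in W_l\setminus W_{l-1}.
\]
The upper bound is clear. The $\varpi_i$ lie in a common closed chamber of $W$, so $\langle\varpi_i-w\varpi_i,\varpi_l\rangle\geq0$ for all $i$. The inequality is strict for $i=l$, because $w\varpi_l\neq\varpi_l$. Hence $\langle\nu-w\nu,\varpi_l\rangle\geq c\nu_l$, which gives the lower bound.

Start from the $W_0$-invariant polynomial $f_0(x)=(x-\nu)(H_j)$. Suppose that $f_{l-1}$ is $W_{l-1}$-invariant, of bounded degree $d$, and bounded on the unit ball around $\nu$. The polynomial
\[
e(x)=\prod_{w\in W_l,\ w\notin W_{l-1}}\frac{|x-w\nu|^2}{|\nu-w\nu|^2}
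\]
is $W_{l-1}$-invariant. Let $f_l(x)$ be the sum of $(f_{l-1}e^{d+1})(wx)$ over the cosets $W_{l-1}w$ in $W_l$. It is $W_l$-invariant.

Let $|x-\nu|\leq1$. Then $e(x)=1+O(1/\nu_l)$. For $w\in W_l$ outside $W_{l-1}$, we have $e(wx)=O(\nu_l^{-2})$ and $f_{l-1}(wx)=O(\nu_l^d)$. So $f_l=f_{l-1}+O(1/T)$ on this ball, and $Q_j=f_r$ has the required properties.
\end{proof}

We write $D=(D_1,\dots,D_r)$, where $D_j=-i\nabla_{H_j}$.

\begin{proposition}\label{central}
Suppose that $T\geq1$. There are bounded, formally self-adjoint elements $\Omega_1,\dots,\Omega_r$ of the center of $U(\fg)$, and bounded elements $U_{ji}$, with the following property. If $v$ transforms under $\fm$ according to an irreducible unitary representation $\sigma$, then
\begin{equation}\label{casselman}
\Omega_jv=q_j(D)v+\sum_iU_{ji}E_iv.
\end{equation}
Here $q_j$ is a real polynomial of bounded degree, depending on $\nu$ and $\sigma$, and the coefficients of $q_j(t)-t_j$ are at most $C_\sigma/T$ in modulus.
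\end{proposition}

\begin{proof}
Let $Q$ be the invariant polynomial on $\fg_\CC^*$ that extends $\lambda\mapsto Q_j(-i\lambda)$. We view the $X_a$ as affine coordinates on $\fg^*_\CC$, with origin at $i\nu$. We first show that $Q$ has bounded coefficients in these coordinates.

Let $L$ be the subspace where all the $\bar X_i$ vanish. By $A$-invariance, $Q|_L$ depends only on the coordinates of $\fm+\fa$. Being $\fm$-invariant, it is determined linearly by its restriction to $\fh_\CC^*$. So $Q|_L$ has bounded coefficients, by Lemma \ref{weyl}. Now consider the map
\[
\fn_\CC\times L\to\fg_\CC^*,\qquad(E,\lambda)\mapsto\Ad^*(e^E)\lambda.
\]
In our coordinates it is polynomial, with bounded coefficients. Its differential at $(0,i\nu)$ is the identity on $L$. In the directions $E_i$ and the coordinates $\bar X_i$ it is diagonal, with entries of modulus $\langle\nu,\alpha_i\rangle/T_{\alpha_i}\geq\frac12$. By the inverse function theorem, the image of the unit ball contains a ball of fixed radius. The invariant polynomial $Q$ is bounded on that ball, and this proves the claim.

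Let $\Omega$ be the central element whose Harish-Chandra image is $Q|_{\fh^*_\CC}$. By Duflo's formula \cite{Du}, $\Omega$ is obtained by applying to $Q$ a fixed differential operator with constant coefficients, and then symmetrizing. The first operation preserves the bounds on the coefficients, because $T_\alpha\geq1$. The second sends a monomial in the coordinates $X_a$ to the symmetrized product of the operators $X_a$. Hence $\Omega$ is bounded, and so is $\Omega_j=\frac12(\Omega+\Omega^*)$. At the points $\lambda$ that are imaginary on $\fh$, the Harish-Chandra image of $\Omega^*$ is the complex conjugate of that of $\Omega$.

Order the monomials of $\Omega_j$ with the $\bar X_i$ on the left and the $E_i$ on the right. Since $\Omega_j$ commutes with $\fa$, a monomial with no factor $E_i$ has no factor $\bar X_i$. The sum of these monomials is the Harish-Chandra projection of $\Omega_j$ to the center of $U(\fm+\fa)$. Let $\lambda_\sigma\in i\mathfrak t^*$ be the infinitesimal character of $\sigma$. Since $H_j+\rho(H_j)=i(\nu(H_j)+D_j)$, we obtain (\ref{casselman}) with
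\[
q_j(t)=\re Q_j(\nu+t-i\lambda_\sigma),\qquad t\in\fa^*\simeq\RR^r.
\]
Lemma \ref{weyl} gives the bound on the coefficients.
\end{proof}

\section{Proof of Theorem \ref{main}}

The operator $1-P$ fails to be invertible at every point of the spectrum, and these points become very dense as $\nu$ grows. Nevertheless, $1-P$ controls the derivatives $\omega(u)$ uniformly in $\nu$. By Proposition \ref{quadrature}, these are the only derivatives that enter the discretization error.

\begin{proposition}\label{apriori}
There is $T_0$, depending only on $G$ and $\kappa$, such that for every $k$ there are $k'$ and $C$ with the following property. Let $\nu$ satisfy {\rm(\ref{regular})}, let $u,u_0\in\mathcal S$ with $u_0$ flat, and suppose that
\[
(1-P)u=h+u_0.
\]
Then $\|\omega(u)\|_{-s,k}\leq C\|h\|_{-s,k'}$. Moreover, if $\omega(u)=0$, then $u$ is flat. In rank one, the same holds for any $T_0>0$, with constants depending on $T_0$.
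\end{proposition}

\begin{proof}
All the operators involved commute with the projections onto the irreducible summands of $L^2(\Gamma\backslash G)$. We may therefore replace $u$, $u_0$ and $h$ by their components in one summand, provided that the constants do not depend on the summand. The component $u$ is $M$-invariant, and all its norms $\|u\|_{-s,l}$ are finite. Each $\Omega_j$ acts on the summand by a {\it real} scalar $c_j$.

We write $v\equiv v'$ when
\[
\|v-v'\|_{-s'}\leq C\|h\|_{-s,k'}
\]
for some $s'$, $k'$ and $C$ that are independent of $\nu$, of the summand, and of $u$ and $u_0$. By Lemma \ref{sobolev}, this relation is preserved by bounded elements of $U(\fg)$, and by integrals of $R_\nu(y)$ over compact sets. We first prove that
\begin{equation}\label{goal}
E_iu\equiv0,\qquad\nabla_{H_j}\nabla_{H_l}u\equiv0.
\end{equation}

\medskip\noindent{\it Step 1: horospherical derivatives of high order.}
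We have $ER_\nu(y)=R_\nu(y)\Ad(y^{-1})E$ for $E\in\fn$. So the tensor $v=(E_{i_1}\cdots E_{i_n}u)$ satisfies
\[
v=R_\nu(\kappa\tau^{\otimes n})v+(E_{i_1}\cdots E_{i_n}h),
\]
where $\tau$ is the coadjoint action of $S$ on $\fn^*$. By (\ref{contract}), the operator on the right has norm at most $C\theta^n$ on $H^{-s}$, with $C$ independent of $n$. For a fixed large $n$, it follows that $v\equiv0$.

Let $U(\fn)_\mu$ be the weight space of $U(\fn)$ of weight $\mu$ under $\fa$. We have shown that $U(\fn)_\mu u\equiv0$ whenever the height of $\mu$ is large enough. We treat the finitely many other weights by descending induction on the height, ending with $\mu=0$.

Fix such a $\mu$, and assume that $U(\fn)_{\mu'}u\equiv0$ for all $\mu'$ of greater height. Let $v=Eu$, where $E$ belongs to an irreducible $\fm$-submodule of $U(\fn)_\mu$. If $\mu=0$, we take $v=u$. By the induction hypothesis $E_iv\equiv0$, and hence $R(n)v\equiv v$ for $n$ in a compact subset of $N$. Furthermore, $\Ad(y^{-1})E=e^{-\mu(\log y)}E$ modulo greater heights. Applying $E$ to the equation, we find
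\begin{equation}\label{abelian}
v\equiv P_\mu v+Eu_0,\qquad P_\mu=\int\kappa(y)\,e^{-\mu(\log y)}R_\nu(e^{\log y})\,dy.
\end{equation}
The term $Eu_0$ vanishes unless $\mu=0$ and $u_0\neq0$. We call this the {\it exceptional case}.

The operator $P_\mu$ commutes with $D$, and it is given by a smooth density on $\fa$. Hence, for a polynomial $q$ of bounded degree, the norm of $q(D)P_\mu$ on $H^{-s'}$ is at most a constant times the largest modulus of a coefficient of $q$.

\medskip\noindent{\it Step 2: an alternative.}
We claim that either $v\equiv0$, or there is a bounded $\zeta\in\fa^*_\CC$, with $\re\zeta\leq0$ on $\fa^+$, such that
\begin{equation}\label{eigen}
\nabla_{H_j}v\equiv\zeta(H_j)v\qquad(1\leq j\leq r).
\end{equation}
In the exceptional case, we claim that (\ref{eigen}) holds with $\zeta=0$.

By Proposition \ref{central},
\begin{equation}\label{relation}
(q_j(D)-c_j)v\equiv0.
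\end{equation}
Outside the exceptional case, (\ref{abelian}) turns this into $(q_j(D)P_\mu-c_j)v\equiv0$. So there is a constant $C_2$ such that $v\equiv0$ if $|c|\geq C_2$.

Suppose now that $|c|<C_2$. The map $q=(q_j):\RR^r\to\RR^r$ differs from the identity by $O(1/T_0)$, in $C^1$ norm on bounded sets. For large $T_0$, the contraction principle gives a {\it real} $t$ with $|t|\leq C_2+1$ and $q(t)=c$. In the exceptional case, (\ref{casselman}) applied to $u_0$ gives $c=q(0)$, and we take $t=0$. In both cases,
\[
q_j(x)-c_j=x_j-t_j+\sum_l\epsilon_{jl}(x)(x_l-t_l),
\]
where the $\epsilon_{jl}$ are polynomials of bounded degree with coefficients $O(1/T_0)$. Put $v_l=(D_l-t_l)v$. By (\ref{abelian}) we have $v_l\equiv P_\mu v_l$, also in the exceptional case, because $Du_0=0$. So (\ref{relation}) becomes
\[
v_j+\sum_l\epsilon_{jl}(D)P_\mu v_l\equiv0.
\]
The Sobolev index in this relation does not depend on $T_0$. For large $T_0$, a Neumann series gives $v_j\equiv0$. This is (\ref{eigen}) with $\zeta=it$. Only finitely many conditions on $T_0$ arise during the induction, and none of them involves $\Gamma$.

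\medskip\noindent{\it Step 3: the alternative in rank one, for bounded $\nu$.}
Suppose that $r=1$, and that $\nu$ lies in a compact subset of $(0,\infty)$. Let $H$ be the positive unit vector of $\fa$. The Casimir element is equal to $H^2+2\rho H-\sum Y_l^2$ modulo $U(\fg)\fn$. So (\ref{relation}) is replaced by
\[
((H+\rho)^2-c)v\equiv0,\qquad c\in\RR.
\]
In the exceptional case $c=-\nu^2$. Otherwise, as in Step 2, either $v\equiv0$ or $c$ is bounded. We factor the operator as $(\nabla_H-\zeta_+)(\nabla_H-\zeta_-)$, where
\[
\zeta_\pm=\pm\sqrt c-i\nu\quad\text{if }c\geq0,\qquad\zeta_\pm=\mp i\sqrt{-c}-i\nu\quad\text{if }c<0.
\]
Then $|\mathrm{Im}\,\zeta_+|\geq\nu$ and $\re\zeta_-\leq0$. In the exceptional case $\zeta_-=0$. The distribution $v'=(\nabla_H-\zeta_-)v$ satisfies
\[
E_iv'\equiv0,\qquad\nabla_Hv'\equiv\zeta_+v',\qquad v'\equiv P_\mu v'\equiv\hat\kappa(\zeta_+-\mu)v'.
\]
If $\re\zeta_+\leq\rho+1$, then $v'\equiv0$ by (\ref{rankone}) and compactness.

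If $\re\zeta_+>\rho+1$, then $Hv'\equiv xv'$ with $x=\sqrt c-\rho>1$. The untwisted average $R(\kappa)=\int\kappa(y)R(y)\,dy$ then satisfies
\[
R(\kappa)v'\equiv\hat\kappa(x)v',\qquad\hat\kappa(x)\geq\hat\kappa(1)>1.
\]
Consider $R(\kappa)$ on the subspace of $H^{-s'}(\Gamma\backslash G)$ with the finitely many relevant $M$-types, where $s'>0$ is even. By Lemma \ref{recover} and Hennion's theorem, its essential spectral radius is at most $\theta^{s'}<1$. It is a contraction for the $L^2$ norm. So its spectral projector for $\{|\lambda|>1\}$ vanishes on the dense subspace of $L^2$ vectors, and is zero. Hence $(\hat\kappa(x)-R(\kappa))^{-1}$ is uniformly bounded, and again $v'\equiv0$. In both cases (\ref{eigen}) holds with $\zeta=\zeta_-$.

\medskip\noindent{\it Step 4: end of the induction.}
If $v\equiv0$, there is nothing to prove. In the exceptional case, (\ref{eigen}) gives $\nabla_{H_j}\nabla_{H_l}u\equiv0$. In the remaining cases we integrate (\ref{eigen}), and we obtain $R_\nu(e^H)v\equiv e^{\zeta(H)}v$ for bounded $H$. Then (\ref{abelian}) gives $(1-\hat\kappa(\zeta-\mu))v\equiv0$. By (\ref{symbol}),
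\[
|\zeta-\mu|^2\,v\equiv0.
\]
If $\mu\neq0$, then $|\zeta-\mu|$ is bounded below, because $\mu>0$ and $\re\zeta\leq0$ on $\fa^+$. So $v\equiv0$, and the induction continues. If $\mu=0$, then $\nabla_{H_j}\nabla_{H_l}u\equiv\zeta(H_j)\zeta(H_l)u\equiv0$. This proves (\ref{goal}).

\medskip\noindent{\it Step 5: recovering the lost derivatives.}
We apply the second part of Lemma \ref{recover} to the equation of Step 1, with $n=1$. Together with (\ref{goal}), it gives $\|E_iu\|_{-s,k}\leq C\|h\|_{-s,k'}$. Next, $\Ad(y^{-1})(H_jH_l)-H_jH_l$ lies in $U(\fs)\fn$. So $v=\nabla_{H_j}\nabla_{H_l}u$ satisfies
\[
v=Pv+\nabla_{H_j}\nabla_{H_l}h+\sum_iR_\nu(\phi_i)E_iu,
\]
with $\phi_i\in C_c^\infty(S)$ independent of $\nu$. A second application of Lemma \ref{recover} proves the estimate of the proposition.

Finally, suppose that $\omega(u)=0$. Then (\ref{casselman}) reduces to
\[
(c_j-q_j(0))u=\sum_l\frac{\partial q_j}{\partial t_l}(0)\,D_lu.
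\]
Applying $D$, we see that either $Du=0$ or $c=q(0)$. In the second case $Du=0$ as well, because $dq(0)$ is invertible. In rank one, the same argument applies to the Casimir element, with $q(t)=-(\nu+t)^2$, for every $\nu>0$. So $u$ is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $T_0$ from Proposition \ref{apriori}. Take $k$ from Proposition \ref{quadrature}, and then $k'$ from Proposition \ref{apriori}. Let $C_3$ be the product of the two corresponding constants. It depends neither on $\nu$ nor on the partition. We fix a partition of small mesh $\delta$, with $C_3\delta\leq\frac12$, and we consider the random Bowen--Series transformation of Section 2.

Let $\nu$ satisfy (\ref{regular}). Let $u_0\in\mathcal S$ be flat, and let $u$ be a $\Gamma$-invariant distribution on $Z\times B$, of order at most $m_0$, such that
\begin{equation}\label{jordan}
(1-\LL_\nu^*)u=u_0|_{Z\times B}.
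\end{equation}
The expression $\tilde Pu$ involves only the values of $u$ on $Z\times B$. So $\tilde Pu+u_0$ is an element of $\mathcal S$, and by (\ref{jordan}) it extends $u$. We denote it again by $u$. Then
\[
(1-P)u=(\tilde P-P)u+u_0.
\]
Propositions \ref{apriori} and \ref{quadrature} give
\[
\|\omega(u)\|_{-s,k}\leq C_3\delta\,\|\omega(u)\|_{-s,k}\leq\tfrac12\|\omega(u)\|_{-s,k}.
\]
This norm is finite, so $\omega(u)=0$ and $u$ is flat. In particular $\tilde Pu=u$, and therefore $u_0=0$.

By Lemma \ref{fredholm}, every fixed distribution of $\LL_\nu^*$ has order at most $m_0$. Taking $u_0=0$ in (\ref{jordan}), we see that it is the restriction of a $\Gamma$-invariant flat distribution. Conversely, such a restriction is fixed, and it determines the flat distribution. With Theorem \ref{poisson}, this proves the first assertion. It also shows that all $\Gamma$-invariant flat distributions belong to $\mathcal S$.

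The general case of (\ref{jordan}) now shows that $\ker(1-\LL_\nu^*)^2=\ker(1-\LL_\nu^*)$ in the dual of $C^{m_0}$. By Lemma \ref{fredholm}, the number $1$ is either outside the spectrum of $\LL_\nu$ on $C^{m_0}$, or an isolated eigenvalue of finite multiplicity. So it is semisimple, which is the third assertion. We thus have
\[
C^{m_0}=\ker(1-\LL_\nu)\oplus(1-\LL_\nu)C^{m_0}.
\]
The annihilator of the second summand is $\{u_f:f\in\ee_\nu\}$. Consequently, the pairing between this space and $\ker(1-\LL_\nu)$ is perfect. The elements of $\ker(1-\LL_\nu)$ are smooth. Every linear form on the finite-dimensional space $\ee_\nu$ can be written as $f'\mapsto\int f'\bar f\,dx$ for a unique $f\in\ee_\nu$. This proves the second assertion.
\end{proof}

\begin{remark}\rm
The period function is given by an integral formula. Define
\[
\phi_f(z,\xi)=\int_{F_z}\overline{f(x)}\,e^{(\rho+i\nu)(b(x,\xi)-b(z,\xi))}\,dx.
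\]
By the Poisson representation, $\langle u_{f'},\phi_f\rangle=\int_{\Gamma\backslash X}f'\bar f\,dx$ for all $f'\in\ee_\nu$. Hence $\psi_f$ is the spectral projection of $\phi_f$, that is, for small $\epsilon>0$,
\[
\psi_f=\frac1{2\pi i}\oint_{|\lambda-1|=\epsilon}(\lambda-\LL_\nu)^{-1}\phi_f\,d\lambda.
\]
\end{remark}

\end{document}
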